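# Hurwitz stacks at primes dividing the order of the group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertin and Romagny proved that the stack of admissible $G$-covers of stable curves is smooth and proper over $\mathbb Z[1/|G|]$. For every finite group, genus and number of branch points, we give a necessary and sufficient condition for a component to remain proper at a prime dividing $|G|$: its restrictions to pairs of pants must have good reduction. In particular, it suffices to invert the orders of the pants subgroups. In every genus $h\ge2$ we then determine exactly the good places of explicit towers of components. As an application, every genus $3$ curve in characteristic $11$ has an étale Galois cover with group $\mathrm{PSL}_{20}(\mathbb F_{11})$.

## 1. Introduction

### Previous results

The main theorem of Bertin–Romagny [BR, Thm 6.9] says that the compactified Hurwitz stack is smooth and proper over $\mathbb Z[1/|G|]$; see also [ACV] and [W]. Using tame covers, it extends to a smooth stack over $\mathbb Z$ (Wewers [W]). For general $G$, the ring $\mathbb Z[1/|G|]$ is, to my knowledge, still the best known base for properness. At primes $p$ dividing $|G|$, the closest results concern Hurwitz spaces of dimension $0$ or $1$.

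- For three-point covers, Raynaud [R] and Obus [O1, O2] give good reduction criteria when the Sylow $p$-subgroup is cyclic. Bouw–Wewers [BW2] treat $\mathrm{SL}_2(\mathbb F_p)$; see also Bouw [B].
- For four-point covers of the line, Bouw–Wewers [BW1] describe the reduction when $p$ is odd and the Sylow $p$-subgroup has order $p$ and dihedral normalizer.
- For one-point $\mathrm{PSL}_2(\mathbb F_p)$-covers of elliptic curves, Chen [C] proves bad reduction results. One step uses purity to carry good reduction from the generic curve to a cusp.

The models of [AO, AOV, AR, H] change the moduli problem at $p$. They do not decide when the stack of admissible covers itself is proper.

### Setting

Fix a finite group $G$ and integers $h,b\ge 0$ with $2h-2+b>0$. Let $\Sigma$ be an oriented surface of genus $h$ with $b$ punctures, and put $\pi=\pi_1(\Sigma)$. Let $\mathcal H$ be the stack over $\mathbb Z$ of connected tame admissible $G$-covers of stable $b$-pointed curves of genus $h$ (see §2). Over $\mathbb Z[1/|G|]$ it is the union, over all ramification data, of the marked stacks of [BR].

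The components of $\mathcal H_{\overline{\mathbb Q}}$, where $\overline{\mathbb Q}\subset\mathbb C$, correspond to the orbits $\Omega$ of the pure mapping class group on $\mathrm{Epi}(\pi,G)/\mathrm{Inn}(G)$.

Put $\kappa=\overline{\mathbb F}_p$ and $W=W(\kappa)$. A *place* $v$ above $p$ is an embedding of $\overline{\mathbb Q}$ in an algebraic closure of $W[1/p]$. We write $R$ for the ring of integers of a finite extension $F$ of $W[1/p]$, enlarged when needed.

Since $\mathcal H_R$ is smooth over $R$, an orbit $\Omega$ determines a connected component $\mathcal Z$ of $\mathcal H_R$. We say that the component is *proper at $v$* if $\mathcal Z$ is proper over $R$. It is then smooth and proper.

Let $U=\mathbb P^1\smallsetminus\{0,1,\infty\}$ and
$$\Phi=\pi_1(U(\mathbb C))=\langle\gamma_1,\gamma_2,\gamma_3\mid\gamma_1\gamma_2\gamma_3=1\rangle .$$
A homomorphism from $\Phi$ to a finite group is *good at $v$* if the corresponding torsor extends to an étale torsor over $U_R$ for some $R$.

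A *pair of pants* $P\subset\Sigma$ is a piece of a pants decomposition. An oriented identification $P\cong U(\mathbb C)$ turns $\varphi:\pi\to G$ into a homomorphism $\varphi|_P:\Phi\to G$. Its goodness does not depend on the identification, because $S_3$ acts on $U$ over $\mathbb Z$.

### New results

**Theorem A.** *Let $\varphi\in\Omega$ and let $v$ be any place. The following are equivalent.*

(a) *The component $\mathcal Z$ is proper at $v$.*

(b) *Some smooth pointed curve over an algebraically closed extension of $\kappa$ has $|\Omega|$ non-isomorphic covers in $\mathcal Z$.*

(c) *$\varphi|_P$ is good at $v$ for every pair of pants $P$.*

(d) *For one pants decomposition, $\psi|_P$ is good at $v$ for all $\psi\in\Omega$ and all pieces $P$.*

**Corollary B.** *Let $\mathcal Y$ be a union of connected components of $\mathcal H$. Let $N$ be the least common multiple of the orders $|\varphi(\pi_1P)|$, where $\varphi$ runs over the monodromies of smooth complex covers in $\mathcal Y$ and $P$ runs over the pairs of pants. Then $\mathcal Y$ is smooth and proper over $\mathbb Z[1/N]$.*

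Since $N$ divides $|G|$, this contains the theorem of Bertin–Romagny.

**Corollary C.** *Suppose that a Sylow $p$-subgroup $Q$ of $G$ is cyclic and that $m_G=|N_G(Q)/C_G(Q)|\le2$. (For example, take $G=\mathrm{PSL}_2(\mathbb F_q)$ with $p\nmid 2q$.) Then the component of $\varphi$ is proper at $v$ if and only if $\varphi(\gamma)$ has order prime to $p$ for every simple closed curve $\gamma$.*

The criterion can also be evaluated for groups with very large Sylow subgroups. Take $h\ge2$, $b=0$ and an odd integer $\ell\ge5$. Let $\zeta$ be the $\ell$-th root of unity with $\zeta^4=e^{2\pi\sqrt{-1}/\ell}$, and put $K=\mathbb Q(\zeta)$ and $O=\mathbb Z[\zeta,1/\ell]$. Let
$$\rho:\mathrm{Mod}(\Sigma,*)\to\mathrm{PGL}_d(O)$$
be the $\mathrm{SO}(3)$ quantum representation with Kauffman parameter $-\zeta$ and with the point $*$ coloured $\ell-3$.

Let $\lambda$ be a maximal ideal of $O$, of residue characteristic $r$. Restricting $\rho$ to the point-pushing subgroup $\pi$ and reducing modulo $\lambda^n$ gives a surjection $\varphi_n:\pi\to G_n$ onto a finite group.

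**Theorem D.** *For every $n\ge1$, the component of $\varphi_n$ is proper at a place $v$ above $p$ if and only if one of the following holds:*

- *$p\nmid\ell r$;*
- *$p=r$, $p\equiv\pm1\pmod\ell$, and $v$ induces $\lambda$ or $\bar\lambda$ on $K$.*

**Corollary E.** *In (1) and (2), "curve" means a smooth projective connected curve over an algebraically closed field.*

1. *For every prime $p\ge11$ and every $h\ge2$, one fixed infinite closed subgroup of some $\mathrm{PGL}_d(W(\mathbb F_{p^2}))$ is a quotient of $\pi_1^{\text{ét}}(X)$ for every genus $h$ curve $X$ in characteristic $p$.*
2. *Let $h\ge3$ and let $\ell\ge5$ be prime. If $p\equiv1\pmod\ell$, every genus $h$ curve in characteristic $p$ has an étale Galois cover with group $\mathrm{PSL}_d(p)$. If $p\equiv-1\pmod \ell$, the same holds for $\mathrm{PSU}_d(p)$.*
3. *Let $\ell=5$ and $h\ge3$, so that $d=20,75,\dots$ grows exponentially with $h$. For $G=\mathrm{PSU}_d(4)$, the stack $\mathcal H$ has a component that is smooth and proper over $\mathbb Z[1/10]$ and is not proper at $2$ or $5$.*

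In (3), every prime up to $d+1$ divides $|G|$, so the theorem of [BR] has to invert all of them.

Theorem A reduces the general problem to three-point covers. I do not claim to solve the three-point problem for all groups.

## 2. Preliminaries

A *tame admissible $G$-cover* is a stable curve $C$, marked by disjoint étale divisors $B_1,\dots,B_b$, with a $G$-action preserving each $B_i$. On every geometric fibre we require the following.

- Each $B_i$ is one orbit, and $C/G$ has genus $h$.
- The action is free away from the nodes and the $B_i$.
- All stabilizers have invertible order.
- The stabilizer of a node preserves its two branches and acts on their tangent lines by inverse characters.

Write $\mathcal M\subset\overline{\mathcal M}$ for $\mathcal M_{h,b}\subset\overline{\mathcal M}_{h,b}$. The next result is known [W]; we recall why it does not need $|G|$ to be invertible.

**Proposition 1.** *The stack $\mathcal H$ is a separated Deligne–Mumford stack, smooth and of finite type over $\mathbb Z$. The map $\delta:\mathcal H\to\overline{\mathcal M}$, $C\mapsto C/G$, is flat and quasi-finite, and it is étale over $\mathcal M$.*

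*Proof.* The genus of $C$ and the degrees of the $B_i$ are bounded. Stable marked curves with a $G$-action form a stack that is finite and unramified over the stack of stable marked curves.

Near a fibre satisfying the conditions above, stabilizers have invertible order, so their actions linearize. Étale locally, $C$ is $\operatorname{Spec}\mathcal O[u]$ or $\operatorname{Spec}\mathcal O[u,w]/(uw-s)$, with $\mu_e$ acting on $u,w$ with weights $1,-1$. Hence the conditions are open. Moreover $C/G$ is a stable pointed curve whose formation commutes with base change.

The map $C\to[C/G]$ is an étale torsor over a balanced twisted curve. Such torsors lift uniquely along nilpotent thickenings, so the cover and the twisted curve have the same deformations. By [Ol, §1] these are unobstructed. On versal bases, $\delta$ is given by $t_i=s_i^{e_i}$ at the nodes and by the identity in the other coordinates. ∎

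We use three standard facts.

**Purity** (Zariski–Nagata). On a regular scheme, finite étale covers extend uniquely across closed subsets of codimension at least $2$.

**Abhyankar's lemma** [SGA1, XIII.5]. Let $X$ be a strictly henselian regular local scheme of residue characteristic $p$. Let $f_1,\dots,f_\nu$ be part of a regular system of parameters, with each $V(f_i)$ generically of characteristic $0$. Then every finite étale cover of $X\smallsetminus V(f_1\cdots f_\nu)$ splits after adjoining $m$-th roots of the $f_i$, for some $m$ prime to $p$. For a $G$-torsor one can take $m$ to be the prime-to-$p$ part of $|G|$.

**Pinching** (see [BR, §7.5]). A pants decomposition determines a stable curve $D_0$ over $\mathbb Z$, glued from copies of $(\mathbb P^1;0,1,\infty)$. The complex covers of $D_0$ in the component $\Omega$ are exactly those obtained by pinching some $\psi\in\Omega$. Over the copy of $U$ indexed by $P$, such a cover has monodromy $\psi|_P$.

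We also record the basic properties of goodness. It depends only on the kernel of a homomorphism, and it passes to quotients and finite products. A homomorphism with image of order prime to $p$ is good, by Grothendieck's specialization theorem [SGA1, XIII.2].

For a good homomorphism, Abhyankar's lemma shows that the images of the $\gamma_j$ have order prime to $p$. It also shows that the normalization of $\mathbb P^1_R$ in the torsor is smooth and tamely ramified along disjoint sections.

## 3. Proof of Theorem A

The two main ingredients are classical: deformation of admissible covers, as in the patching arguments of Harbater–Stevenson, Saïdi and Wewers, and purity. For the latter, compare [C], which treats $(h,b)=(1,1)$ and $G=\mathrm{PSL}_2(\mathbb F_p)$.

### Local notation

For a closed point $x$ of $\overline{\mathcal M}_\kappa$, let $S$ be the strict henselization of $\overline{\mathcal M}_R$ at $x$. Let $D\to S$ be the universal curve, and put $\mathcal Z_S=\mathcal Z\times_{\overline{\mathcal M}_R}S$.

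The nodes of $D$ have local equations $z_1z_2=t_i$ for $1\le i\le\nu$. Together with a uniformizer of $R$, the $t_i$ are part of a regular system of parameters of $S$. Put $S^\circ=\{t_1\cdots t_\nu\ne0\}$.

For $p\nmid e$, let $S_e$ be obtained from $S$ by adjoining all the $t_i^{1/e}$. It is regular, local and finite over $S$. Let $S_e^\circ$ be the preimage of $S^\circ$.

For a geometric point $y$ of $\mathcal M_R$, let $n(y)$ be the number of isomorphism classes of covers in $\mathcal Z$ of the corresponding fixed curve. In characteristic $0$ we have $n(y)=|\Omega|$.

Choose a section of $D\to S$ avoiding the nodes and marked points. Let $Y\to S^\circ$ classify covers in $\mathcal Z$ together with a lift of this section. The automorphism group of such a cover is the centre $Z(G)$, which acts freely on the lifts. So $Y$ is an algebraic space. By Proposition 1 it is étale, separated and of finite type over $S^\circ$, hence a scheme. Its fibre at $y$ has $n(y)\,[G:Z(G)]$ points.

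For such a morphism, the fibre cardinality cannot decrease under generization, and the morphism is finite over the open set where this cardinality is maximal [EGA IV, 18.2.8–9]. In particular $n$ cannot decrease under generization, and $n\le|\Omega|$.

### (b) implies (a)

Since $\mathcal M_\kappa$ is irreducible, (b) gives $n=|\Omega|$ at its generic point. Now fix any closed point $x$ of $\overline{\mathcal M}_\kappa$.

*Step 1: extension over the smooth locus.* The map $Y\to S^\circ$ is finite over an open set containing $S^\circ[1/p]$ and the generic point of the special fibre. The complement of this open set has codimension at least $2$.

By purity, this finite étale cover extends to $S^\circ$. By Abhyankar's lemma, the extension splits over $S_e^\circ$ for some $e$ prime to $p$. Therefore each cover in $\mathcal Z$ of the geometric generic fibre of $D$ is defined over $S_e^\circ$ outside codimension $2$.

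Let $D_e^\circ$ be $D\times_SS_e^\circ$ with its marked sections removed. It is smooth over $S_e^\circ$, hence regular. By purity again, each of these covers extends to a $G$-torsor on all of $D_e^\circ$.

*Step 2: extension over the boundary.* Let $\mathcal D_e\to S_e$ be the twisted curve with coarse space $D\times_SS_e$ and index $e$ at every node and marking [Ol, §1]. Its charts at the nodes are
$$\big[\operatorname{Spec}\mathcal O_{S_e}[u,w]/(uw-t_i^{1/e})\,\big/\,\mu_e\big],\qquad z_1=u^e,\quad z_2=w^e .$$
At a marking $z=0$, the chart is $[\operatorname{Spec}\mathcal O_{S_e}[u]/\mu_e]$ with $z=u^e$.

These charts are regular. The complement of $D_e^\circ$ is a normal crossings divisor, and all its components are flat over $R$. Its branches have the following equations:

- at the $i$-th node: $u$, $w$, and the $t_j^{1/e}$ with $j\neq i$;
- at a marking: $u$ and all the $t_j^{1/e}$;
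- at other points of the closed fibre: all the $t_j^{1/e}$.

Let $m$ be the prime-to-$p$ part of $|G|$. Passing from the charts of $\mathcal D_e$ to those of $\mathcal D_{em}$ adjoins an $m$-th root of each of these equations. By Abhyankar's lemma, each torsor from Step 1 extends étale locally on $\mathcal D_{em}$. The extensions are unique by normality, so they glue to a $G$-torsor on $\mathcal D_{em}$.

Let $C$ be the coarse space of this torsor. At a node, the torsor is given by a homomorphism $\mu_{em}\to G$, with kernel $\mu_a$, say. There $C$ is induced from
$$\operatorname{Spec}\mathcal O_{S_{em}}[u^a,w^a]/(u^aw^a-t_i^{a/em}),$$
with its balanced action of $\mu_{em}/\mu_a$. The description at a marking is similar.

Thus $C$ is a nodal curve with a tame balanced action. It is stable, because its log canonical bundle is pulled back from that of $D$. Its geometric fibres are connected, because they are reduced and the generic one is connected. So $C$ defines an $S$-morphism $S_{em}\to\mathcal Z_S$.

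*Step 3: properness.* We have obtained a morphism $\coprod S_{em}\to\mathcal Z_S$, with finitely many summands, whose image contains the generic fibre of $\mathcal Z_S\to S$. The source is finite over $S$ and the target is separated, so the image is closed. The generic fibre is dense because $\delta$ is flat. Hence the morphism is surjective, and $\mathcal Z_S\to S$ is proper.

Properness spreads to an étale neighbourhood of $x$. As $x$ varies, these neighbourhoods cover an open substack of $\overline{\mathcal M}_R$ containing the special fibre. Since $\overline{\mathcal M}_R$ is proper over $R$, this open substack is everything. So $\mathcal Z$ is proper over $\overline{\mathcal M}_R$, and hence over $R$.

### (a) implies (c), and (c) implies (d)

Given $P$, choose a pants decomposition containing it. Pinching $\varphi$ gives a point of $\mathcal Z(F)$ above $D_0$. By (a), it extends to $\mathcal Z(R)$ after enlarging $R$. The quotient curve of the extension is $D_{0,R}$, because $\overline{\mathcal M}$ is separated. Over the copy of $U_R$ indexed by $P$, the extension is a $G$-torsor. So $\varphi|_P$ is good.

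Every $\psi\in\Omega$ has the form $\varphi\circ f_*$ for a mapping class $f$. Then $\psi|_P$ is identified with $\varphi|_{f(P)}$. So (c) implies (d).

### (d) implies (b)

Let $D_0$ be the stable curve of the given decomposition. Let $x$ be its reduction, and let $o:\operatorname{Spec}R\to S$ be the section classifying $D_{0,R}$. Let $C_1,\dots,C_{|\Omega|}$ be the covers in $\mathcal Z$ of the geometric generic fibre of $D\to S$. Fix one of them, $C_j$.

Since $\delta$ is proper in characteristic $0$, the point $C_j$ of $\mathcal Z_S$ specializes to a point above the generic point of $o$. This point is an admissible cover $C_0$ of $D_{0,\overline F}$.

By the pinching description and (d), the restrictions of $C_0$ to the normalized components of $D_0$ are good. They therefore extend to smooth tame covers of $\mathbb P^1_{R'}$, for a finite extension $R'$ of $R$. The points above $0,1,\infty$ extend to disjoint sections. Along these sections, the stabilizers and their tangent characters are constant.

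Glue the sections in the same pairs as in $C_0$. This gives a tame admissible cover of $D_{0,R'}$ extending $C_0$. Hence $C_j$ specializes to a point $z\in\mathcal Z_S$ above the closed point of $S$.

Choose an affine étale chart $V\to\mathcal Z_S$ and a point $z'\in V$ above $z$. As $V$ is quasi-finite over the henselian scheme $S$, the scheme $V_0=\operatorname{Spec}\mathcal O_{V,z'}$ is open in $V$ and finite over $S$. Its image in $\mathcal Z_S$ is open and contains $z$, so the geometric point $C_j$ lifts to $V_0$.

Consequently $C_j$ extends to a family in $\mathcal Z$ over the normalization $S'$ of $S$ in a finite extension of its function field. Choose one $S'$ that works for all $j$.

Let $S'^\circ$ be the preimage of $S^\circ$. Since $\delta$ is étale over $\mathcal M$, the scheme of isomorphisms between the extensions of $C_i$ and $C_j$ is étale over $S'^\circ$. For $i\ne j$ its generic fibre is empty, so it is empty. Thus the $|\Omega|$ covers remain non-isomorphic at any geometric point of $S'^\circ$ of characteristic $p$. Such points exist, which proves (b). ∎

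### Proof of Corollary B

Let $p\nmid N$. Every restriction to a pair of pants has image of order prime to $p$, so it is good. By Theorem A, every component of $\mathcal Y_R$ is proper. Apply this to the finitely many $p$ that divide $|G|$ but not $N$, and use properness over $\mathbb Z[1/|G|]$. Faithfully flat descent gives properness over $\mathbb Z[1/N]$. ∎

### Proof of Corollary C

Every nontrivial simple closed curve is homotopic to an end of a pair of pants. So the condition is necessary, by Theorem A.

Conversely, assume the condition and put $H=\varphi(\pi_1P)$. If $p\nmid|H|$, then $\varphi|_P$ is good. Otherwise $H$ is not cyclic, so $\varphi|_P$ defines a cover with exactly three branch points, all of index prime to $p$.

For a group with nontrivial cyclic Sylow $p$-subgroup, the invariant $m$ equals the index of the centralizer of a subgroup of order $p$ in its normalizer. Hence $m_H$ divides $m_G$.

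If $m_H=1$, Burnside's theorem gives a surjection $H\to\mathbb Z/p$. This is impossible, since $H$ is generated by elements of order prime to $p$. So $m_H=2$.

Obus [O1, Prop. 8.1] proves that a three-point $H$-cover with cyclic Sylow $p$-subgroup, $m_H=2$ and branching indices prime to $p$ has potentially good reduction. So (c) of Theorem A holds. ∎

## 4. Three-point covers of rank two

Keep $\ell$, $K$, $O$, $\lambda$ and $r$ as in §1. Let $\tau:\Phi\to\mathrm{SL}_2(O)$ satisfy $\tau(\gamma_j)^\ell=1$, and let $u_j^{\pm1}\in\mu_\ell$ be the eigenvalues of $\tau(\gamma_j)$. Write $\{u\}=u+u^{-1}$. The Fricke trace identity gives
$$\Delta:=\operatorname{tr}\tau([\gamma_1,\gamma_2])-2=\big(\{u_3\}-\{u_1u_2\}\big)\big(\{u_3\}-\{u_1/u_2\}\big).\tag{1}$$
The representation $\tau$ is absolutely irreducible if and only if $\Delta\neq0$. In that case the three traces $\{u_j\}$ determine it up to isomorphism.

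**Proposition 2.** *Assume $\Delta\ne0$. Let $v$ be a place above $p\nmid\ell$, inducing the prime $\mathfrak p$ of $K$. The following are equivalent.*

(i) *$\tau\bmod\lambda$ is good at $v$.*

(ii) *$\tau\bmod\lambda^n$ is good at $v$ for all $n$.*

(iii) *$\sigma(\Delta)<0$ for every $\sigma\in\mathrm{Gal}(K/\mathbb Q)$ with $\sigma\lambda=\mathfrak p$.*

For $O/\lambda=\mathbb F_p$, criteria of this kind are in [B, Thm 4.2] and [BW2]. The rigidity argument below is familiar from the theory of Shimura curves. We give a proof in the generality we need.

*Proof.* Condition (ii) depends only on the kernel of $\widehat\Phi\to\mathrm{GL}_2(K_\lambda)$. It is unchanged by twisting with a $\mu_\ell$-valued character, because such characters are good.

*Geometric realization.* Twist $\tau$ by the character $\gamma_1\mapsto u_1$, $\gamma_2\mapsto u_2$. Put
$$\alpha_0=\frac{u_1}{u_2u_3},\qquad \alpha_1=\frac{u_2}{u_1u_3},\qquad \alpha_t=u_1u_2u_3,\qquad \alpha_\infty=\frac{u_3}{u_1u_2}.$$
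Their product is $1$. None of them equals $1$, because $\Delta\ne0$. The twisted representation has local eigenvalues
$$(1,\alpha_0\alpha_t),\qquad(1,\alpha_1\alpha_t),\qquad(\alpha_t^{-1},\alpha_\infty).$$

These are the local eigenvalues of Euler's hypergeometric local system with parameters $\alpha_\bullet$ (see [DM, §2]). So, for suitable exponents, the twisted representation is isomorphic to
$$\mathbb H=H_1(C_t,\mathbb Q)\otimes_{\mathbb Q[\mu_\ell]}K,\qquad C_t:\ y^\ell=x^{a_0}(x-1)^{a_1}(x-t)^{a_t}.$$
Here $C_t$ is the smooth projective model, which may be disconnected.

For $\sigma\in\mathrm{Gal}(K/\mathbb Q)$, the intersection pairing gives an invariant nondegenerate Hermitian form on $\mathbb H\otimes_\sigma\mathbb C$. Its signature is given by the two Hodge numbers.

Choose an eigenbasis for $\sigma\tau(\gamma_1)$ in which the form is $\pm\mathrm{diag}(1,\epsilon)$ with $\epsilon=\pm1$. In this basis $\sigma\tau(\gamma_2)=\left(\begin{smallmatrix}a&\beta\\-\epsilon\bar\beta&\bar a\end{smallmatrix}\right)$, and
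$$\sigma(\Delta)=-\epsilon\,|\beta|^2\,|\sigma(u_1-u_1^{-1})|^2 .$$
Hence:

$(*)$ $\sigma(\Delta)<0$ if and only if the Hodge subbundle of the $\sigma$-part has rank $0$ or $2$.

Since $p\nmid\ell$, the curves $C_t$ form a smooth proper family over $U_W$. Let $J$ be its relative Jacobian. The ring $O_\lambda$ is a direct factor of $\mathbb Z_r[\mu_\ell]$. Let $X$ be the corresponding factor of $J[r^\infty]$. Its rational Tate module is $\mathbb H\otimes_KK_\lambda$.

If $r\ne p$, then $X$ is étale over $U_W$. So (i) and (ii) hold, and (iii) is vacuous.

Assume from now on that $r=p$. The embeddings $O_\lambda\to W$ correspond to the $\sigma$ with $\sigma\lambda=\mathfrak p$. The Dieudonné crystal of $X$ splits accordingly into $\sigma$-parts of rank $2$. Fix $t_0\in U(W)$ and put $A=W[[t-t_0]]$.

*(iii) implies (ii).* By $(*)$, the Hodge filtration of $X$ is a sum of whole $\sigma$-parts. So it has exactly one $O_\lambda$-stable lift along any square-zero extension of Artin local $W$-algebras.

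By Grothendieck–Messing theory [M], the closed fibre of $X_A$ with its $O_\lambda$-action has a unique deformation. Therefore $X_A\cong X_{t_0}\times_WA$.

Given $n$, choose $R$ so that all points of $X_{t_0}[p^n]$ are defined over $F$. The normalization of $U_R$ in $X[p^n]_F$ then splits over $R[[t-t_0]]$. So it is étale near one closed point, and hence at the generic point of $U_\kappa$. By purity it is étale over $U_R$. This proves (ii).

*(ii) implies (iii).* By (ii), for each $n$ the cover $X[p^n]_F$ extends to a finite étale cover of $U_R$, for some $R$. This cover splits over the strictly henselian ring $A\otimes_WR$. So the Tate module of $X$ over $A[1/p]$ is pulled back from $W[1/p]$. It is therefore the pullback of the Tate module of $X_{t_0}$.

Tate's theorem [T, Thm 4] says that the generic fibre functor on $p$-divisible groups is fully faithful over a normal noetherian domain of generic characteristic $0$. It gives an $O_\lambda$-linear isomorphism $X_A\cong X_{t_0}\times_WA$.

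Thus the Hodge subbundle of each $\sigma$-part is horizontal for the crystalline connection, which is the Gauss–Manin connection [BBM]. Horizontality over $A$ implies horizontality over $U_K$. Since $\mathbb H\otimes_\sigma\mathbb C$ is irreducible, this subbundle has rank $0$ or $2$. Now apply $(*)$.

*(i) implies (ii).* Let $\Gamma$ be the inverse limit of the good finite quotients of $\Phi$ that kill all the $\gamma_j^\ell$. By [SGA1, XIII.2], $\Gamma$ classifies the covers of $\mathbb P^1_\kappa$ that are étale over $U_\kappa$ and have ramification indices dividing $\ell$.

The fundamental group of the Fermat curve of degree $\ell$ over $\kappa$ is a subgroup of $\Gamma$ of index $\ell^2$. It has $p$-cohomological dimension at most $1$, because $H^2_{\text{ét}}(-,\mathbb F_p)$ vanishes for all proper curves over $\kappa$. Since $p\nmid\ell$, it follows that $\mathrm{cd}_p\Gamma\le1$.

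By (i), $\tau\bmod\lambda$ factors through $\Gamma$. The kernel of $\mathrm{SL}_2(O_\lambda)\to\mathrm{SL}_2(O/\lambda)$ is pro-$p$. So by [S, I.3.4] there is a continuous lift $\tau':\Gamma\to\mathrm{SL}_2(O_\lambda)$.

The eigenvalues of $\tau'(\gamma_j)$ lie in $\mu_\ell$ and are congruent to $u_j^{\pm1}$ modulo $\lambda$. Hence they equal $u_j^{\pm1}$. So $\tau'\cong\tau$ over $K_\lambda$, which gives (ii).

Finally, (ii) trivially implies (i). ∎

## 5. Proof of Theorem D

Restricting quantum representations to the point-pushing subgroup is an idea of Koberda–Santharoubane [KS]. The colour $c=\ell-3$ was used by Funar–Lochak [FL].

We use the following properties of the theory of [BHMV]; see also [DGS, §2].

- The colours are $0,2,\dots,\ell-3$. A triple of colours is *admissible* if it satisfies the triangle inequalities and has sum at most $2\ell-4$.
- A surface with coloured boundary has a free $O$-module $V$. For any pants decomposition, $V$ has a basis indexed by the admissible colourings of the cutting curves.
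- Cutting along curves decomposes $V$ as a sum, over colours, of tensor products. This decomposition is compatible with the mapping class groups of the pieces.
- The Dehn twist about a curve coloured $i$ acts by $\zeta^{i(i+2)}$. In genus $0$ these operators define a linear representation.

### Restriction to a pair of pants

Let $P$ be a pair of pants. After an isotopy, assume that $*\in P$. Let $\partial_1,\partial_2,\partial_3$ be its boundary curves. Let $\partial'_s$ be the curve enclosing $\partial_s$ and $*$, as in the lantern relation. Put
$$M_s=\zeta^{-1}\,T_{\partial'_s}T_{\partial_s}^{-1}\qquad(s=1,2,3),$$
where $T$ denotes the action of a Dehn twist.

The twist about $*$ acts by $\zeta^{c(c+2)}=\zeta^3$. So the lantern relation gives $M_1M_2M_3=1$.

Pushing $*$ along $\gamma_s$ is the mapping class $T_{\partial_s'}T_{\partial_s}^{-1}$. (The opposite convention inverts all three, which changes nothing below.) So the $M_s$ define a linear lift of $\rho|_P$.

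By the cutting rule, this lift is a direct sum of *blocks* $\tau_{ijk}$. The block $\tau_{ijk}$ acts on the module of the four-holed sphere coloured $(i,j,k,c)$. Its multiplicity is the rank of $V(\Sigma\smallsetminus P;i,j,k)$.

If $\partial_s$ has colour $i$, admissibility forces the colour of $\partial'_s$ to be $\ell-3-i$ or $\ell-1-i$. Put $\omega=\zeta^2=-e^{\pi\sqrt{-1}/\ell}$. The corresponding eigenvalues of $M_s$ are
$$\zeta^{(i+3)(i+1)-i(i+2)-1}=\omega^{i+1},\qquad \zeta^{(i+1)(i-1)-i(i+2)-1}=\omega^{-(i+1)} .$$

So every block has rank at most $2$. A block of rank $1$ is a $\mu_\ell$-valued character. A block of rank $2$ is a representation as in §4, with
$$(u_1,u_2,u_3)=(\omega^{i+1},\omega^{j+1},\omega^{k+1}).$$

**Lemma 3.** *Every block of rank $2$ has $\Delta<0$.*

*Proof.* Put $m=\ell-1-k$. Both $(i,j,m)$ and $(i,j,m-2)$ are admissible. Therefore
$$|i-j|<m<i+j+2<2\ell-m .$$
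Formula (1) becomes
$$\Delta=4\Big(\cos\frac{m\pi}\ell-\cos\frac{(i+j+2)\pi}\ell\Big)\Big(\cos\frac{m\pi}\ell-\cos\frac{(i-j)\pi}\ell\Big).$$
By the inequalities, the first factor is positive and the second is negative. ∎

Let $P_0$ be obtained from a one-holed torus in $\Sigma$ by cutting along a nonseparating curve. Its complement is an annulus together with a surface of genus $h-1$ with one boundary component.

**Lemma 4.** *For every colour $i$, the block $\tau_{iic}$ occurs in $\rho|_{P_0}$. It has rank $1$ if $i=0$, and rank $2$ otherwise. If $\sigma\in\mathrm{Gal}(K/\mathbb Q)$ is neither the identity nor complex conjugation, then one of the blocks $\tau_{iic}$ of rank $2$ has $\sigma(\Delta)>0$.*

*Proof.* The annulus coloured $(i,i)$ has rank $1$. One of $(\ell-3)/2$ and $(\ell-1)/2$ is even; call it $g$. The triple $(g,g,c)$ is admissible, so the one-holed torus coloured $c$ has nonzero module. Further handles can be coloured $0$. Hence the multiplicity of $\tau_{iic}$ is positive.

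The curve $\partial_3'$ can only have colour $0$ or $2$. The colour $0$ always occurs, and the colour $2$ occurs exactly when $i\ne0$. This gives the ranks.

Write $\sigma(\zeta)=\zeta^a$, with $a\not\equiv\pm1\pmod\ell$. For $i\neq0$, formula (1) gives
$$\sigma(\Delta)=4\Big(\cos\frac{2\pi a}\ell-\cos\frac{2\pi a(i+1)}\ell\Big)\Big(\cos\frac{2\pi a}\ell-1\Big).$$
Since $\ell$ is odd, there is an odd integer $i+1\in[1,\ell-2]$ with $a(i+1)\equiv\pm1\pmod\ell$. For this choice $i\ne0$, and both factors are negative. ∎

### Conclusion of the proof

*The case $p\mid\ell$.* On the block $\tau_{ccc}$, the two eigenvalues of $M_1$ have a ratio of order $\ell$. This remains true modulo $\lambda$. So the order of $\varphi_n|_{P_0}(\gamma_1)$ is divisible by $p$, and $\varphi_n|_{P_0}$ is not good. By Theorem A, the component is not proper at $v$.

*The case $p\nmid\ell$.* Let $\mathfrak p$ be the prime of $K$ induced by $v$, and put
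$$E=\{\sigma\in\mathrm{Gal}(K/\mathbb Q):\sigma\lambda=\mathfrak p\}\subset(\mathbb Z/\ell)^\times .$$
If $p\ne r$, then $E$ is empty. If $p=r$, it is a coset of the subgroup generated by $p$. So the condition in Theorem D says exactly that $E\subset\{\pm1\}$.

Suppose that $E\subset\{\pm1\}$. By Lemma 3 and Proposition 2, every block of rank $2$ is good modulo $\lambda^n$. The blocks of rank $1$ are good because $p\nmid\ell$. So $\varphi_n|_P$ is good for every $P$, and Theorem A gives properness.

Conversely, suppose that the component is proper at $v$. Then $\varphi_n|_{P_0}$ is good, and so is its quotient $\varphi_1|_{P_0}$.

Twist the linear lift of $\rho|_{P_0}$ by the inverse of the character $\tau_{00c}$, and reduce modulo $\lambda$. The result has a trivial summand, so it has the same kernel as its projectivization $\varphi_1|_{P_0}$. It is therefore good.

Since $\tau_{00c}$ is good, every $\tau_{iic}\bmod\lambda$ is good. Proposition 2 and Lemma 4 now give $E\subset\{\pm1\}$. ∎

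### Proof of Corollary E

If the component of $\varphi_n$ is proper at a place above $p$, it surjects onto $\overline{\mathcal M}_R$. Then every genus $h$ curve in characteristic $p$ has a connected étale $G_n$-cover.

(1) One of $p\pm1$ is congruent to $2$ modulo $4$. For $p\ge11$, half of it is an odd integer $\ell\ge5$, and $p\equiv\pm1\pmod\ell$. Choose $\lambda$ above $p$, and a place $v$ inducing $\lambda$. Then $O_\lambda$ embeds in $W(\mathbb F_{p^2})$.

By Theorem D, every $G_n$ is a quotient of $\pi_1^{\text{ét}}(X)$. This group is topologically finitely generated, so it has only finitely many surjections onto each $G_n$. By compactness, it surjects onto $\varprojlim G_n\subset\mathrm{PGL}_d(O_\lambda)$.

As $\ell\ge5$ is odd, there is a $\sigma\neq\pm1$ in $\mathrm{Gal}(K/\mathbb Q)$. By Lemma 4, the $\sigma$-conjugate of some block sends $[\gamma_1,\gamma_2]$ to a matrix of trace greater than $2$. So $\rho([\gamma_1,\gamma_2])$ has infinite order, and $\varprojlim G_n$ is infinite.

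(2) Let $\ell\ge5$ be prime, let $h\ge3$, and write $|O/\lambda|=r^f$. Detcherry–Godfard–Santharoubane [DGS, Thm 1.3] prove that $\rho\bmod\lambda$ maps $\mathrm{Mod}(\Sigma,*)$ onto $\mathrm{PSL}_d(r^f)$ if $f$ is odd, and onto $\mathrm{PSU}_d(r^{f/2})$ if $f$ is even.

The subgroup $G_1$ is normal in this simple group. It is nontrivial, since it contains an element of order divisible by $\ell$. So it is the whole group. Now apply Theorem D with $r=p$ and $f=1$ or $2$.

(3) Take $\ell=5$ and $\lambda=(2)$, so that $f=4$ and $G_1=\mathrm{PSU}_d(4)$. The Verlinde formula gives
$$d=\sum_\pm\frac{1\pm\sqrt5}2\Big(\frac{5\pm\sqrt5}2\Big)^{h-1}.$$
By Theorem D, the component of $\varphi_1$ is proper at $v$ exactly when $p\ne2,5$. The same then holds for its Galois conjugates. Descent, as in Corollary B, gives the statement over $\mathbb Z[1/10]$. ∎
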